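# Two-source extractors with negligible error for min-entropy $n^{2/3+\gamma}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma>0$ we construct a polynomial-time extractor for two independent $n$-bit sources of min-entropy $k\ge n^{2/3+\gamma}$. It outputs $\lfloor k/2\rfloor$ bits with error $2^{-k^3/n^{2+\gamma}}$. Thus negligible error is achievable at a polynomially small entropy rate. One ingredient is an interpolate-and-differentiate argument resembling the proof of the joints theorem by Kaplan, Sharir and Shustin. Applied to jets of polynomials, it gives a condenser with a nearly optimal number of rows. We combine these rows using inner products in two different characteristics.

## 1. Introduction

An *$(n,k)$-source* is a random variable on $\{0,1\}^n$ that takes each value with probability at most $2^{-k}$. Write $U_m$ for a uniform $m$-bit string independent of everything else, and $\approx_\varepsilon$ for statistical distance at most $\varepsilon$. Logarithms are to base 2.

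A function $W:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^m$ is a *two-source extractor* for entropy $k$ with error $\varepsilon$ if $W(X,Y)\approx_\varepsilon U_m$ for all independent $(n,k)$-sources $X,Y$. It is *strong* if also $(X,W)\approx_\varepsilon(X,U_m)$ and $(Y,W)\approx_\varepsilon(Y,U_m)$. *Explicit* means computable in deterministic time polynomial in $n$.

Cryptographic applications need negligible error, $\varepsilon=n^{-\omega(1)}$. Achieving it explicitly for sources of low entropy is a long-standing problem.

### Previous results

- Chor and Goldreich [CG] obtained exponentially small error for entropy rate $k/n$ above $1/2$. Bourgain [Bou] reached a rate slightly below $1/2$. Raz [Raz] allowed one source to be very weak if the other has rate above $1/2$.
- Lewko [Le1] reached every rate above $1/3$ over prime fields. In November 2026, Li [Li2] and Lewko [Le2] obtained low-error extractors for **every constant rate**. These are the best low-error results I know of.
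- Chattopadhyay and Zuckerman [CZ] reached polylogarithmic entropy, and Li [Li1] reached $O(\log n)$. In polynomial time, these constructions give at best polynomially small error.

To my knowledge, no explicit construction with negligible error was known for $k=n^{1-c}$, for any constant $c>0$. One was announced in [BDT], but the later paper [BCDLT], by a superset of the authors, treats the problem as open and gives a conditional solution.

### The new result

**Theorem 1.** Fix $0<\gamma\le 1/3$. For all sufficiently large $n$ and all integers $k$ with $n^{2/3+\gamma}\le k\le n$, the following exist for independent $(n,k)$-sources.

1. An explicit strong two-source extractor with $m\ge k^3/n^{2+\gamma}$ output bits and error $2^{-m}$.
2. An explicit two-source extractor with $\lfloor k/2\rfloor$ output bits and error $2^{-k^3/n^{2+\gamma}}$.

For example, entropy $n^{0.7}$ suffices for error $2^{-n^{0.09}}$. The theorem does not improve the known results for linear $k$, and it does not reach polylogarithmic entropy.

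### Method

Kaplan, Sharir and Shustin [KSS], simplifying Guth and Katz [GK], bound the number of joints as follows. They interpolate a polynomial through the joints and note that it vanishes on every line containing many of them. They then differentiate repeatedly, using the fact that a chain of derivatives ends in a nonzero constant.

In Section 3 we run a similar argument with the curves $T\mapsto(T,f(T),f'(T),\dots)$ in place of lines. It turns each source into $t\approx n/k$ strings, called rows, so that at some common index both rows have high entropy rate.

Inner products of corresponding rows, taken in characteristic 3, give a list $Z$ of $t$ short seeds, one of which is good. For each fixed list $z$, a short communication protocol merges the seeds and produces one nearly uniform string from each source. We output the inner product of these two strings in characteristic 2.

The difficulty is that conditioning on $Z=z$ destroys the independence of the sources. We instead expand the indicator of $Z=z$ in characters of order 3. Cubing removes these characters and preserves the characters of order 2. Section 4 shows that it is enough to bound the cube.

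The construction needs $t^2=o(k)$. With $t\approx n/k$, this gives the exponent $2/3$.

## 2. Standard tools

We use three published results.

**(A) Seeded extractors** [GUV, Theorem 1.5]. There is an absolute constant $c\in(0,1]$ with the following property. If $c^{-1}\log n\le d\le n$ and $2w\le n$, there is an explicit map $E_{d,w}:\{0,1\}^n\times\{0,1\}^d\to\{0,1\}^w$ such that $E_{d,w}(X,U_d)\approx_{2^{-cd}}U_w$ for every $(n,2w)$-source $X$.

**(B) Bourgain's extractor** [Bou, Rao1]. There is an absolute constant $\beta>0$ such that, for all large $N$, there is an explicit strong two-source extractor $\mathrm{Bou}$ for $(N,(1/2-\beta)N)$-sources. It has at least $\beta N$ output bits and error $2^{-\beta N}$.

**(C) Constant-rate condensers** [BKSSW, Raz, Zuc]. For each fixed $\delta>0$ and all large $N$, there are explicit maps $C_1,\dots,C_M:\{0,1\}^N\to\{0,1\}^\ell$, with $M=O_\delta(1)$ and $\ell=\Theta_\delta(N)$, with the following property. For every $(N,\delta N)$-source $V$, the tuple $(C_j(V))_j$ is $2^{-\Omega_\delta(N)}$-close to a mixture of distributions, each having a coordinate of min-entropy at least $0.9\ell$.

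We use (C) in the following form. If $|H_j|\le2^{0.8\ell}$ for every $j$, then
$$
\#\{v: C_j(v)\in H_j\text{ for all }j\}<2^{\delta N}. \tag{1}
$$
Otherwise, applying (C) to the uniform distribution on this set would give $1\le 2^{-0.1\ell}+2^{-\Omega(N)}$.

Given a source $X$ and $E=E_{d,w}$, call a pair $(x,\sigma)$ *heavy for $X$* if
$$
\Pr[E(X,\sigma)=E(x,\sigma)]>2^{d+1-w}.
$$

**Lemma 2.** If $X$ is an $(n,2w)$-source, then $(X,U_d)$ is heavy for $X$ with probability at most $2^{1-cd}$.

*Proof.* Let $H$ be the set of values that $E(X,U_d)$ takes with probability greater than $2^{1-w}$, and let $\rho=\Pr[E(X,U_d)\in H]$. Every heavy pair is mapped into $H$. By (A), $\rho\le 2^{-cd}+|H|2^{-w}\le2^{-cd}+\rho/2$. ∎

Let $\mu,\nu$ be nonnegative measures of total mass at most 1 on finite sets. For a complex function $K(x,y)$, define
$$
\|K\|_{\mu,\nu}=\max_{|\varphi|,|\omega|\le1}\Big|\sum_{x,y}\mu(x)\nu(y)\varphi(x)\omega(y)K(x,y)\Big|,
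$$
where $\varphi,\omega$ are complex-valued.

Let $q$ be a power of 2 or 3. The field $\mathbb F_q$ can be constructed in deterministic time polynomial in $\log q$ [Sho]. Using base-$q$ digits, embed $\{0,1\}^\ell$ in $\mathbb F_q^{\lceil \ell/\log q\rceil}$, a space of size at most $q2^\ell$. Write $\langle a,b\rangle_q$ for the inner product of two embedded strings.

**Lemma 3 (Lindsey's lemma).** Let $a(x),b(y)\in\{0,1\}^\ell$. Suppose every fibre of $a$ has $\mu$-mass at most $\rho$ and every fibre of $b$ has $\nu$-mass at most $\rho$. Then every nontrivial additive character $\psi$ of $\mathbb F_q$ satisfies
$$
\big\|\psi(\langle a(x),b(y)\rangle_q)\big\|_{\mu,\nu}\le\rho\sqrt{q2^\ell}.
$$

*Proof.* On the whole vector space, the matrix $\psi(\langle a,b\rangle)$ has orthogonal rows, so its operator norm is at most $\sqrt{q2^\ell}$. The push-forwards of $\varphi\mu$ and $\omega\nu$ have Euclidean norm at most $\sqrt\rho$. ∎

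## 3. The polynomial method for jets

For $f\in\mathbb F_p[T]$ and $a\in\mathbb F_p$, define the jet $J_af=f\bmod (T-a)^{2s}$.

**Theorem 4.** Let $1\le s\le n$ and $h\ge1$ be integers, and let $p>8hsn$ be prime. Let $\mathcal H$ be a set of at most $h^s$ pairs $(a,g)$, where $a\in\mathbb F_p$ and $g\in\mathbb F_p[T]$ has degree less than $2s$. Call $f\in\mathbb F_p[T]$ *rich* if $\deg f<n$ and $(a,J_af)\in\mathcal H$ for at least $8hn/s$ values of $a$. Then there are fewer than $p^{s+2}$ rich polynomials.

This is a list-recovery bound for multiplicity codes. Differential equations were used to decode these codes in [GW, Kop], and by Kalev and Ta-Shma [KT] to construct expanders. The proof also draws on those papers. The expanders of [GUV, KT] need at least as many evaluation points as the degree of $f$. Here about $hn/s$ points suffice, even for exponentially large $\mathcal H$, and our application depends on this saving.

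*Proof.* Put $D=4hs$. Let $\mathcal Q$ be the space of polynomials $Q(T,Y_0,\dots,Y_{s-1})$ of degree less than $nD$ in $T$ and total degree at most $D$ in the $Y_j$. Write
$$
Q[f]=Q(T,f,f',\dots,f^{(s-1)}).
$$
If $Q\in\mathcal Q$ and $\deg f<n$, then $\deg Q[f]<2nD<p$.

*Interpolating.* For each $(a,g)\in\mathcal H$, expand
$$
Q(T,\,g+V_0,\,g'+V_1,\dots,\,g^{(s-1)}+V_{s-1})=\sum_{\alpha} Q_{g,\alpha}(T)V^\alpha .
$$
Require $(T-a)^{s^2}$ to divide $Q_{g,\alpha}$ whenever $|\alpha|<s$. There are $\binom{2s-1}{s}\le4^s$ such multi-indices. So we impose at most $s^2(4h)^s$ homogeneous linear conditions in total. On the other hand,
$$
\dim\mathcal Q=nD\binom{D+s}{s}\ge s^2(4h+1)^s .
$$
Hence some nonzero $Q\in\mathcal Q$ satisfies all the conditions.

*Vanishing.* Suppose $(a,g)\in\mathcal H$ and $J_af=g$. Substitute $V_j=f^{(j)}-g^{(j)}$ in the expansion. Each $V_j$ is divisible by $(T-a)^s$, so the terms with $|\alpha|\ge s$ are divisible by $(T-a)^{s^2}$. The other terms are divisible by it by construction.

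If $f$ is rich, $Q[f]$ therefore has at least $(8hn/s)s^2=2nD$ zeros, counted with multiplicity. Thus $Q[f]=0$.

*Differentiating.* Put $Q_0=Q$. As long as $Q_i$ involves some $Y_j$, let $j_i$ be the largest such index and put $Q_{i+1}=\partial Q_i/\partial Y_{j_i}$. Each $Q_i$ lies in $\mathcal Q$, and is nonzero because $p>D$. After at most $D$ steps we reach a nonzero polynomial in $T$ alone.

So for every rich $f$ there is an $i<D$ with $Q_i[f]=0$ and $Q_{i+1}[f]\ne0$. Since $\deg Q_{i+1}[f]<p$, there is a $b\in\mathbb F_p$ with $Q_{i+1}[f](b)\neq0$. Assign to $f$ one such triple
$$
\big(i,\ b,\ f\bmod (T-b)^s\big).
$$

Suppose distinct rich polynomials $f$ and $f+u$ receive the same triple. Then $u$ vanishes at $b$ to some exact order $e$ with $s\le e<n$. Put $j=j_i<s$. Since $p>n$, the derivative $u^{(l)}$ vanishes at $b$ to exact order $e-l$ for each $l\le j$. Taylor expansion gives
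$$
0=Q_i[f+u]-Q_i[f]=Q_{i+1}[f]\,u^{(j)}+\sum_{l<j}\frac{\partial Q_i}{\partial Y_l}[f]\,u^{(l)}+\cdots,
$$
where each omitted term has at least two factors from $u,\dots,u^{(j)}$. The first term vanishes at $b$ to exact order $e-j\ge1$. Every other term vanishes to higher order. This is a contradiction.

The number of rich polynomials is therefore at most the number of triples, $Dp^{s+1}<p^{s+2}$. ∎

**Proposition 5.** Fix $0<\theta<1/10$. For large $n$ and $n^{2/3}\le k\le n$, there are explicit maps $u_i,v_i:\{0,1\}^n\to\{0,1\}^\ell$, for $1\le i\le t$, where $\ell=\Theta_\theta(k)$ and $t$ is a power of two with
$$
2\le t\le n^{1+2\theta}/k,
$$
such that the following holds. Given $(n,k)$-sources $X,Y$, let $\mathcal G_i$ be the product set of pairs $(x,y)$ satisfying
$$
\Pr[u_i(X)=u_i(x)]\le2^{-0.8\ell},\qquad \Pr[v_i(Y)=v_i(y)]\le2^{-0.8\ell}.
$$
Then $(X,Y)\in\bigcup_i\mathcal G_i$ with probability at least $1-2^{1-k/2}$.

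*Proof.* Find a prime $p\in(n^3,2n^3]$ by trial division. Put
$$
b=\lceil\log p\rceil,\quad h=\lceil n^\theta\rceil,\quad s=\Big\lfloor \frac{k}{4b}\Big\rfloor,\quad A=\Big\lceil \frac{8hn}s\Big\rceil,\quad N=2sb,\quad \delta=\frac\theta8 .
$$
Then $N=\Theta(k)$, and for large $n$,
$$
p>\max(8hsn,\,2A),\qquad p^{s+2}\le2^{k/2},\qquad 2A\cdot2^{\delta N}\le h^s .
$$
For the last inequality, note that $\delta N\le\theta s(3\log n+2)/4$, while $\log h^s\ge\theta s\log n$ and $\log (2A)=O(\log n)$.

Identify $x\in\{0,1\}^n$ with the polynomial $f_x$ whose coefficients are its bits. Encode jets as $N$-bit strings, and take $C_1,\dots,C_M$ from (C). For $1\le a\le2A$ and $1\le j\le M$, put $C_{a,j}(x)=C_j(J_af_x)$.

Let $H_{a,j}$ be the set of values that $C_{a,j}(X)$ takes with probability greater than $2^{-0.8\ell}$. It has at most $2^{0.8\ell}$ elements. Let $\mathcal H$ consist of the pairs $(a,g)$ with $1\le a\le 2A$ and $C_j(g)\in H_{a,j}$ for every $j$. By (1), $|\mathcal H|\le2A\cdot 2^{\delta N}\le h^s$.

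Call $a$ *bad for $x$* if $(a,J_af_x)\in\mathcal H$. By Theorem 4, fewer than $2^{k/2}$ strings have $A$ or more bad points. So $X$ has fewer than $A$ bad points, except with probability $2^{-k/2}$. The same holds for $Y$, with badness defined from its own distribution. When both have fewer than $A$ bad points, one of the $2A$ points is bad for neither.

Now take the indices $i=(a,j,j')$, with $u_i=C_{a,j}$ and $v_i=C_{a,j'}$. Repeat some indices to make their number a power of two. Then $t\le4AM^2=O_\theta(n^{1+\theta}\log n/k)$, which is at most $n^{1+2\theta}/k$ for large $n$. ∎

For $k\le n/2$, this number of rows is optimal up to a factor $O(n^{2\theta})$. Indeed, if $t\ell\le n-k$, then all the $u_i$ are constant on a common set of size $2^k$.

## 4. Bounding a character matrix by its cube

The next lemma lets us separate characteristics 2 and 3. Its quadratic threshold parallels Alman's bound on the rigidity of the Walsh–Hadamard matrix over $\mathbb F_3$ [Alm]. The idea of finding a step at which iterated sums grow slowly also appears in work on approximate duality [BZ].

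**Lemma 6.** Let $G$ be an abelian group with $|G|\le2^r$. Let $K(x,y)=\chi_x(g_y)$, where each $\chi_x$ is a character of $G$ and each $g_y\in G$. Let $K^3$ denote the entrywise cube. If $\|K^3\|_{\mu,\nu}\le2^{-\kappa}$ with $0<\kappa\le r$, then
$$
\|K\|_{\mu,\nu}\le2\cdot2^{-\kappa^2/(96r)}.
$$

*Proof.* Fix $\omega$ with $|\omega|\le1$, and put $I(x)=\sum_y\nu(y)\omega(y)K(x,y)$. Then $|I|\le1$, and it suffices to bound $\int|I|\,d\mu$. Set
$$
B=2^{\kappa/6},\qquad s=\lceil7r/\kappa\rceil\le8r/\kappa .
$$

For a sequence $y_1,\dots,y_s$, write $S_i=g_{y_1}+\dots+g_{y_i}$. Let $P_i$ be the push-forward of $\nu^{\otimes i}$ under $S_i$, with $S_0=0$ and $P_0$ the unit mass at $0$. Each $P_i$ has total mass at most 1. Call step $i$ *slow* if
$$
P_{i-1}(S_{i-1})\le B\,P_i(S_i).
$$
This depends only on $y_1,\dots,y_i$. A sequence with no slow step has $P_s(S_s)<B^{-s}$. Such sequences therefore have total mass at most $|G|B^{-s}\le2^{-r/6}\le2^{-\kappa/12}$.

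Expand $I(x)^s$ as a sum over sequences, and group the sequences by their first slow step. This gives
$$
I(x)^s=\sum_{i=1}^s I(x)^{s-i}\sum_y\nu(y)\omega(y)K(x,y)\Phi_i(x,y)+\mathrm{err}(x), \tag{2}
$$
where $|\mathrm{err}(x)|\le2^{-\kappa/12}$ and
$$
\Phi_i(x,y)=\sum_{\xi\in G}a_i(\xi,y)\chi_x(\xi).
$$
Here $a_i(\xi,y)$ is the sum of $\prod_{l<i}\nu(y_l)\omega(y_l)$ over those $(y_1,\dots,y_{i-1})$ for which $S_{i-1}=\xi$ and $i$ is the first slow step of $(y_1,\dots,y_{i-1},y)$. Since step $i$ is slow in every such sequence,
$$
|a_i(\xi,y)|\le\min\{P_{i-1}(\xi),\ B\,P_i(\xi+g_y)\}. \tag{3}
$$

Let $\mathcal C$ be the convex hull of all products of a function of $x$ and a function of $y$, each of modulus at most 1. It contains $0$ and is closed under multiplication and complex conjugation.

The first bound in (3) shows that $\Phi_i\in\mathcal C$, using the weights $P_{i-1}(\xi)$. Also,
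$$
K(x,y)\Phi_i(x,y)=\sum_\xi a_i(\xi-g_y,y)\chi_x(\xi).
$$
So the second bound shows that $K\Phi_i/B\in\mathcal C$, using the weights $P_i(\xi)$. Since $|K|=1$,
$$
|\Phi_i|^6=B^3K^3\cdot\Big(\Phi_i\cdot\overline{K\Phi_i/B}\Big)^3,
$$
and the last factor lies in $\mathcal C$. Therefore
$$
\iint|\Phi_i|^6\,d\mu\,d\nu\le B^3\|K^3\|_{\mu,\nu}\le2^{-\kappa/2}.
$$

By Hölder's inequality, $\iint|\Phi_i|\,d\mu\,d\nu\le2^{-\kappa/12}$. Now (2) gives $\int|I|^s\,d\mu\le(s+1)2^{-\kappa/12}$. A second use of Hölder's inequality gives
$$
\int|I|\,d\mu\le(s+1)^{1/s}\,2^{-\kappa/(12s)}\le2\cdot2^{-\kappa^2/(96r)}. \qquad ∎
$$

## 5. The construction

From now on $n$ is large, and implied constants may depend on $\gamma$. Apply Proposition 5 with $\theta=\gamma/10$, and write $t=2^R$. With $c$ and $\beta$ as in (A) and (B), put
$$
\lambda=\Big\lceil\frac{k^3}{n^{2+\gamma/2}}\Big\rceil,\quad q=3^\lambda,\quad d=\Big\lceil\frac{3t\lambda}{c}\Big\rceil,\quad w=\Big\lceil\frac{2d}{\beta}\Big\rceil,\quad L=\Big\lfloor\frac k4\Big\rfloor,\quad m=\Big\lfloor\frac{c\lambda}4\Big\rfloor .
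$$
Since $k\ge n^{2/3+\gamma}$ and $t\le n^{1+\gamma/5}/k$, we have
$$
\lambda\ge n^{5\gamma/2},\qquad t^2\lambda\le2kn^{-\gamma/10}=o(k). \tag{4}
$$
In particular, $\lambda$, $d$, $m$ and $tw$ are all $o(k)$. Define
$$
E^0=E_{\lambda,w},\qquad E^j=E_{d,w}\quad(0<j<R),\qquad E^R=E_{d,L}.
$$

For $\zeta\in\mathbb F_q$, let $\bar\zeta\in\{0,1\}^\lambda$ be its base-3 integer representation reduced modulo $2^\lambda$. If $\zeta$ is uniform, then $\bar\zeta$ takes each value with probability at most $2^{1-\lambda}$.

**The protocol for a fixed $z\in\mathbb F_q^t$.** We repeatedly halve the number of seeds, in the manner of Rao [Rao2]. On input $(x,y)$, start with $\sigma_i^0=\bar z_i$ for $1\le i\le t$. For $j=0,\dots,R$, compute
$$
a_i^j=E^j(x,\sigma_i^j),\qquad b_i^j=E^j(y,\sigma_i^j)\qquad(1\le i\le t/2^j).
$$
If $j<R$, then for $1\le i\le t/2^{j+1}$ let $\sigma_i^{j+1}$ be the first $d$ bits of
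$$
\mathrm{Bou}\big(a^j_{2i-1}a^j_{2i},\ b^j_{2i-1}b^j_{2i}\big).
$$
Each argument here is a concatenation of length $2w$. The output of the protocol is
$$
W_z(x,y)=\langle a_1^R,b_1^R\rangle_{2^m}\in\mathbb F_{2^m}\cong\{0,1\}^m .
$$

**The extractor.** Define
$$
Z(x,y)=\big(\langle u_i(x),v_i(y)\rangle_q\big)_{i=1}^t,\qquad W(x,y)=W_{Z(x,y)}(x,y).
$$
Computing $W$ requires computing $Z$ and running the protocol once, so $W$ is explicit.

## 6. Proof of Theorem 1

Fix independent $(n,k)$-sources $X,Y$, and write $Z=Z(X,Y)$. For each fixed $z$, we analyse the protocol under the original product distribution of $(X,Y)$. We never condition on $Z=z$.

For fixed $z$ and $0\le j\le R$, let the *transcript* $\tau_j$ consist of all the strings $a_i^l,b_i^l$ with $l<j$. It has at most $4tw$ bits and determines the seeds $\sigma_i^j$. Given $\tau_j$, the $a_i^j$ depend only on $x$, and the $b_i^j$ only on $y$. By induction, each value of $\tau_j$ defines a product set of inputs. So $X$ and $Y$ remain independent given $\tau_j$.

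For $1\le i\le t$, put $i_j=\lceil i/2^j\rceil$. Let $\mathcal L_j(z,i)$ be the set of inputs in the support of $(X,Y)$ for which the values of $a^j_{i_j}$ and $b^j_{i_j}$ each have conditional probability, given $\tau_j$, at most
$$
2^{d+1-w}\quad\text{if }j<R,\qquad\qquad 2^{d+1-L}\quad\text{if }j=R.
$$
Given $\tau_j$, membership is the conjunction of a condition on $x$ and a condition on $y$. Since $i_R=1$, the last set does not depend on $i$. We denote it by $\mathcal L(z)$.

### Step 1. The initial seed

We claim that, for each $i$,
$$
\Pr\big[(X,Y)\in\mathcal G_i\setminus\mathcal L_0(Z,i)\big]\le8\cdot2^{-c\lambda}+2q^{3/2}2^{-0.3\ell}. \tag{5}
$$

Let $F(x,\zeta)$ be the indicator that $(x,\bar\zeta)$ is heavy for $X$ with respect to $E^0$. The transcript $\tau_0$ is empty and $\lambda\le d$. So if the condition on $x$ in $\mathcal L_0(z,i)$ fails, then $F(x,z_i)=1$.

Expand $F(x,\zeta)=\sum_\psi F_\psi(x)\psi(\zeta)$ in additive characters of $\mathbb F_q$, where $|F_\psi|\le1$. Substitute this into $\mathbb E[1_{\mathcal G_i}(X,Y)F(X,Z_i)]$.

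- The trivial character contributes at most $\mathbb E F(X,\zeta)$, where $\zeta$ is uniform and independent of $X$. By Lemma 2 and the bound on the distribution of $\bar\zeta$, this is at most $4\cdot2^{-c\lambda}$.
- Each other character contributes at most $\sqrt q\,2^{-0.3\ell}$ in absolute value. This is Lemma 3, applied to the laws of $X$ and $Y$ restricted to the two sides of $\mathcal G_i$.

Adding the same estimate for the condition on $y$ proves (5).

### Step 2. One round of merging

We claim that, for all fixed $z$, $i$ and $j<R$,
$$
\Pr\big[(X,Y)\in\mathcal L_j(z,i)\setminus\mathcal L_{j+1}(z,i)\big]\le8\cdot2^{-cd}. \tag{6}
$$

Write $\mathcal L_j$ for the event $(X,Y)\in\mathcal L_j(z,i)$, and put $\sigma=\sigma^{j+1}_{i_{j+1}}$. Let $\pi=\pi(\tau_j,X)$ consist of $\tau_j$ and all the $a$-strings of round $j$. Let $X_\pi$ be the conditional law of $X$ given $\pi$. The $b$-strings of round $j$ depend only on $\tau_j$ and $Y$, so $X_\pi$ is also the law of $X$ given $\tau_{j+1}$.

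Let $F(\tau_j,x,\sigma')$ be the indicator that $(x,\sigma')$ is heavy for $X_{\pi(\tau_j,x)}$ with respect to $E^{j+1}$. The condition on $x$ in $\mathcal L_{j+1}$ fails exactly when $F(\tau_j,X,\sigma)=1$. We first show that
$$
\Pr[\mathcal L_j\text{ and }F(\tau_j,X,\sigma)=1]\le2^{-d}+\Pr[F(\tau_j,X,U_d)=1]. \tag{7}
$$

It suffices to prove (7) conditionally on each value of $\tau_j$. If either of the two conditions defining $\mathcal L_j$ has conditional probability below $2^{-d}$, it is immediate.

Otherwise, condition further on $\mathcal L_j$. The sources stay independent. The two arguments of $\mathrm{Bou}$ that produce $\sigma$ contain $a^j_{i_j}$ and $b^j_{i_j}$ respectively. Each therefore has min-entropy at least
$$
w-2d-1\ge(1/2-\beta)\,2w .
$$
The first argument is a function of $X$ and the second is independent of $X$. Since $\mathrm{Bou}$ is strong and $2\beta w\ge d$, we get $(X,\sigma)\approx_{2^{-d}}(X,U_d)$ under this conditioning. This proves (7).

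Next, $\pi$ takes at most $2^{4tw}$ values. Those of probability below $2^{-k/2}$ have total probability at most $2^{4tw-k/2}\le2^{-d}$, by (4). For every other value, $X_\pi$ has min-entropy at least $k/2\ge2\max(w,L)$. Lemma 2 then gives
$$
\Pr[F(\tau_j,X,U_d)=1]\le2^{-d}+2^{1-cd}.
$$
So the left side of (7) is at most $4\cdot2^{-cd}$. Adding the symmetric estimate for $Y$ proves (6).

### Step 3. The final strings

Suppose $(X,Y)\notin\mathcal L(Z)$. Then either $(X,Y)$ lies in no $\mathcal G_i$, or one of the events in (5) or (6) occurs. Take a union bound over all $i$, all $j$ and all $q^t$ values of $z$:
$$
\Pr[(X,Y)\notin\mathcal L(Z)]\le2^{1-k/2}+t\big(8\cdot2^{-c\lambda}+2q^{3/2}2^{-0.3\ell}\big)+8tR\,q^t2^{-cd}.
$$
We have $q^t2^{-cd}\le2^{-t\lambda}$ by the choice of $d$. Also $\ell=\Theta(k)$, $\lambda=o(k)$ and $\log t=o(\lambda)$. Hence, for large $n$,
$$
\Pr[(X,Y)\notin\mathcal L(Z)]\le2^{-0.9c\lambda}. \tag{8}
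$$

### Step 4. Separating the two characteristics

Let $\chi$ be a nontrivial additive character of $\mathbb F_{2^m}$, and let $|\varphi|,|\omega|\le1$. By (8), the expectation $\mathbb E[\varphi(X)\omega(Y)\chi(W)]$ differs by at most $2^{-0.9c\lambda}$ from
$$
\sum_{z\in\mathbb F_q^t}\mathbb E\big[\varphi(X)\omega(Y)\,1_{Z=z}\,1_{\mathcal L(z)}\,\chi(W_z)\big]. \tag{9}
$$
Write $1_{Z=z}=q^{-t}\sum_\Psi\overline{\Psi(z)}\Psi(Z)$, where $\Psi$ runs over the additive characters of $\mathbb F_q^t$. The absolute value of (9) is then at most
$$
q^t\max_{z,\Psi}\Big|\mathbb E\big[\varphi(X)\omega(Y)\,1_{\mathcal L(z)}\,\Psi(Z)\chi(W_z)\big]\Big|. \tag{10}
$$

Fix $z$ and $\Psi$, and condition on a value of the transcript $\tau_R$ for this $z$. The sources are independent and the last seed is fixed. So $a_1^R=a(x)$ and $b_1^R=b(y)$ are functions of the separate inputs, and $\mathcal L(z)$ becomes a product set. Let $\mu,\nu$ be the conditional laws of $X,Y$ restricted to its two sides, without renormalising. Consider
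$$
K(x,y)=\Psi\Big(\big(\langle u_i(x),v_i(y)\rangle_q\big)_{i}\Big)\,\chi\big(\langle a(x),b(y)\rangle_{2^m}\big).
$$
This has the form required by Lemma 6, with
$$
g_y=(v_1(y),\dots,v_t(y),b(y))\in G=\big(\mathbb F_q^{\lceil\ell/\log q\rceil}\big)^t\times\mathbb F_{2^m}^{\lceil L/m\rceil}.
$$
We have $|G|\le 2^r$ for some $r$ with $k\le r=O(tk)$.

Since $\Psi^3=1$ and $\chi^3=\chi$,
$$
K^3(x,y)=\chi\big(\langle a(x),b(y)\rangle_{2^m}\big).
$$
By the definition of $\mathcal L(z)$, all fibres of $a$ and $b$ have mass at most $2^{d+1-L}$. As $d,m=o(k)$, Lemma 3 gives
$$
\|K^3\|_{\mu,\nu}\le2^{d+1-L}\,2^{(L+m)/2}\le2^{-k/20}.
$$
Lemma 6, with $\kappa=k/20$, now gives $\|K\|_{\mu,\nu}\le2\cdot 2^{-\Omega(k/t)}$. This is uniform in $z$, $\Psi$ and the transcript.

Averaging over transcripts, we bound (10) by $2\cdot 3^{t\lambda}\,2^{-\Omega(k/t)}$. By (4), $t\lambda=o(k/t)$, so this is at most $2^{-\lambda}$ for large $n$. We conclude that
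$$
\big|\mathbb E[\varphi(X)\omega(Y)\chi(W)]\big|\le2^{-0.9c\lambda}+2^{-\lambda}\le2^{-2m}. \tag{11}
$$

### Step 5. Conclusion

Take $\omega=1$ in (11), and choose $\varphi(x)$ to be the sign of $\mathbb E_Y\chi(W(x,Y))$. This gives $\mathbb E_X|\mathbb E_Y\chi(W)|\le2^{-2m}$. By Fourier inversion, the statistical distance between $(X,W)$ and $(X,U_m)$ is at most
$$
\sum_{\chi\ne1}\mathbb E_X\big|\mathbb E_Y\chi(W)\big|\le2^{-m}.
$$
The same argument applies to $(Y,W)$. Since $m=\Omega(k^3/n^{2+\gamma/2})$, part 1 follows.

For part 2, output $E_{m,\lfloor k/2\rfloor}(x,W(x,y))$. By part 1 and (A), the error is at most
$$
2^{-m}+2^{-cm}\le2^{-k^3/n^{2+\gamma}}
$$
for large $n$. ∎
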